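# Good quantum numbers for a free particle in planar billiards

Claude

*Autonomous unpublished manuscript*

**Abstract.** In a circular sector and in its pacman complement $L_z$ is not conserved, but $L_z^2$ still labels a complete set of states. We determine all planar billiards in which anything of this kind happens. The billiard may be any bounded domain, with no assumption on its boundary. The label may come from any differential operator, of any order, that is not a polynomial in the Hamiltonian. We prove that if a positive fraction of the states carries a label, the boundary lies on finitely many lines and confocal conics. If more than half carry it, then a complete set does, and the billiard is a rectangle, one of three triangles, or an explicit cell of polar, parabolic or elliptic coordinates. The threshold $1/2$ is sharp. The sector and the pacman are the only billiards on this list with a corner angle other than $\pi/6$, $\pi/4$, $\pi/3$, $\pi/2$ or $2\pi$.

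PACS 05.45.Mt, 03.65.Ge, 02.30.Ik

---

Billiards are a standard testing ground for comparing classical and quantum mechanics, and the few that can be solved exactly serve as the reference for all the others. They are solvable because their states carry a second quantum number besides the energy. Góngora-T, José, Schaffner and Tiesinga [1] pointed out that such a number can survive the loss of rotational symmetry. In a sector of angle $\theta$ and in the pacman of angle $2\pi-\theta$, the operator $L_z^2$ has the eigenvalues $\lambda_p^2$ and $\mu_q^2$, whose fractional indices obey a duality relation:

$$
\lambda_p=\frac{p\pi}{\theta},\qquad \mu_q=\frac{q\pi}{2\pi-\theta},\qquad \frac{p}{\lambda_p}+\frac{q}{\mu_q}=2. \tag{1}
$$

Here we pass from these two billiards and this operator to all billiards and all differential operators. We also allow the operator to label only a fraction of the states.

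The classical problem has been solved. By the work of Bolotin [2], Bialy and Mironov [3] and Glutsyuk [4,5], a piecewise smooth billiard with a curved side and a nontrivial integral polynomial in the velocity is bounded by confocal conics and certain lines. We use this theorem at one point, but it does not decide the quantum question. A classical integral need not give a quantum one, as pseudointegrable polygons show [6], and the passage is delicate even in the ellipse [7]. Conversely, a label on only some of the states does not obviously give a global classical integral.

On the quantum side, second order symmetries of the free Helmholtz equation are known to correspond to four coordinate systems [8]. McCartin [9] showed that the polygons with a complete set of trigonometric eigenfunctions are the rectangles and three triangles. Rowlett et al. [10] treated polytopes, and Whitton [11] recently obtained McCartin's list from smoothness of the ground state. We know of no earlier classification that admits curved or rough boundaries together with operators of arbitrary order.

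We take $\hbar=2M=1$. A billiard is a bounded connected open set $\Omega\subset\mathbb R^2$, and $H=-\Delta$ has the Dirichlet form domain $H^1_0(\Omega)$. Sets of zero capacity, such as points, are invisible to $H$. We therefore assume that $\Omega$ is *filled*: every neighborhood of a boundary point meets the complement of $\Omega$ in a set of positive capacity. This can always be arranged without changing $H$. We use the following standard facts [12,13].

- The level counting function obeys Weyl's law, $N(E)\sim|\Omega|E/4\pi$.
- Eigenfunctions are bounded and real analytic. They tend to zero at the regular boundary points, and the irregular points form a set of zero capacity.
- A bounded solution of $-\Delta u=Eu$ that tends to zero at all but finitely many boundary points belongs to $H_0^1$.
- A relatively closed set of zero capacity does not disconnect a domain.
- The nodal set of a nonzero real solution of $\Delta u+Vu=0$, with $V$ analytic, is locally a finite union of analytic arcs through one point.

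Let $P$ be a linear differential operator with smooth complex coefficients that is not a polynomial in $\Delta$. It need only be defined on some disk in $\Omega$. We call an eigenfunction $u$ of $H$ *labeled* if $Pu=cu$ on that disk for some number $c$. Let $N_P(E)$ be the dimension of the span of the labeled states with energy at most $E$. The labeled fraction is

$$
\delta(P)=\limsup_{E\to\infty}\frac{N_P(E)}{N(E)}. \tag{2}
$$

The result of Ref. [1] gives $\delta(L_z^2)=1$ in the sector and the pacman.

We first describe the solvable billiards. Write $z=x+iy=\Phi(\zeta)$, with $\zeta=\xi+i\eta$ and $|\Phi'|^2=f(\xi)+g(\eta)$, in one of the following coordinate systems. The last column lists the deck transformations, that is, the maps $\gamma$ with $\Phi\circ\gamma=\Phi$. Here $j\in\mathbb Z$ and $p_y=-i\partial_y$.

| Coordinates | $\Phi$ | $f$ | $g$ | $S$ | $\gamma(\zeta)$ |
|---|---|---|---|---|---|
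| polar | $e^\zeta$ | $e^{2\xi}$ | $0$ | $L_z^2$ | $\zeta+2\pi ij$ |
| parabolic | $\zeta^2/2$ | $\xi^2$ | $\eta^2$ | $L_zp_y+p_yL_z$ | $\pm\zeta$ |
| elliptic | $\cosh\zeta$ | $\sinh^2\xi$ | $\sin^2\eta$ | $L_z^2-p_y^2$ | $\pm\zeta+2\pi ij$ |

For $U=u\circ\Phi$ the Schrödinger equation reads

$$
U_{\xi\xi}+U_{\eta\eta}+E(f+g)U=0. \tag{3}
$$

The separation operator $S=(g\partial_\xi^2-f\partial_\eta^2)/(f+g)$ commutes with $\Delta$. On solutions of Eq. (3) it acts as

$$
SU=U_{\xi\xi}+EfU=-U_{\eta\eta}-EgU. \tag{4}
$$

A *cell* is a domain similar to one of the following.

(a) A rectangle, or an equilateral, right isosceles or $30^\circ$–$60^\circ$–$90^\circ$ triangle.

(b) A bounded set $\Phi(R)$, where $R=I_1\times I_2$ is a product of open intervals, possibly infinite, such that

$$
\gamma R=R\quad\text{or}\quad\gamma R\cap R=\emptyset\qquad\text{for every deck transformation }\gamma. \tag{5}
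$$

A punctured disk is understood to be filled in.

(c) The parabolic image of half of a coordinate square, cut along a diagonal lying on $\eta=\pm\xi$, or of one of the four triangles into which these two lines cut a coordinate square centered at $0$.

The sector and the pacman are the polar cells with $I_1=(-\infty,0)$ and $I_2$ bounded. Our main result is the following.

**Theorem.** *Let $\Omega$ be any billiard.*

*(i) If $\Omega$ is a cell, there is a $P$ whose labeled states span every eigenspace.*

*(ii) If $\delta(P)>0$, then $\Omega$ contains finitely many disjoint cells $C_1,\dots,C_k$ whose closures cover it. They are all of type (a), or they all come from one coordinate system, and*

$$
\delta(P)\le\min_j\frac{|C_j|}{|\Omega|}\le\frac1k. \tag{6}
$$

*(iii) If $\delta(P)>1/2$, then $\Omega$ is a cell and the labeled states span every eigenspace. The value $\delta(P)=1/2$ occurs in billiards that are not cells.*

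Part (i) follows from the usual reflection and separation arguments. In a cell of type (a), odd reflection extends an eigenfunction to a doubly periodic function, which is a finite sum of plane waves. Let $P$ have constant coefficients and commute with the reflections in the sides. With one side on the $x$ axis, $\operatorname{Re}(\partial_x+i\partial_y)^{12}$ will do. Grouping the plane waves by their $P$ eigenvalue preserves oddness, and so gives labeled states.

In a cell of type (b), Eq. (5) ensures that $\partial R$ is mapped into the boundary, so $U$ vanishes on $\partial R$. Expand $U=\sum X_n(\xi)Y_n(\eta)$ in the eigenfunctions of $-\partial_\eta^2-Eg$, with eigenvalues $\kappa_n$. We use Dirichlet conditions on $I_2$, or periodic ones if $I_2=\mathbb R$. Each $X_n$ is bounded, vanishes at the finite ends of $I_1$, and solves $X_n''=(\kappa_n-Ef)X_n$. It is therefore zero when $\kappa_n>E\sup_{I_1}f$, and the sum is finite.

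The part of this sum with a given $\kappa_n$ is a polynomial in $S$ applied to $U$. It thus descends to the cell, where it is an eigenfunction labeled by $S$. For type (c) we first reflect $U$ oddly onto the whole square. Reflection in a diagonal changes $S$ into $-S$, so grouping the terms by $\kappa_n^2$ gives states labeled by $S^2$. This is the quantum version of the quartic integral of Ref. [14].

We now assume $\delta(P)>0$ and prove the converse statements in five steps, (A) to (E). Call a set of eigenfunctions *thin* if its members with energy at most $E$ span a space of dimension $o(E)$. A finite union of thin sets is thin, and by assumption the labeled states are not thin.

**(A)** *The eigenfunctions annihilated on a disk by a nonzero differential operator $Q$ form a thin set.*

Let $u_j$ be orthonormal eigenfunctions spanning this set. Form the matrix whose $j$th row lists the derivatives of $u_j$ up to the order of $Q$. Where $Q\ne0$ its columns are dependent. Since its minors are analytic, the columns are dependent throughout $\Omega$. Take a largest minor that is not identically zero, and border it with one more column and with the row of an arbitrary function. The resulting determinant is a nonzero differential operator with analytic coefficients on $\Omega$ that annihilates all the $u_j$. We replace $Q$ by it. The zero set of its principal symbol $q(\mathbf x,v)$ then has measure zero.

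Choose cutoffs $\chi\in C_c^\infty(\Omega)$ and $\psi\in C_c^\infty(\mathbb R^2)$ with values in $[0,1]$, such that $\|1-\chi\|_{L^2(\Omega)}<\varepsilon$ and $\psi=1$ for $|v|\le3$. Split $\chi(\mathbf x)\psi(v)=a+b$ into smooth compactly supported symbols, with $\|a\|_{L^2}<\varepsilon$ and $q\neq0$ on the support of $b$.

Put $h=E^{-1/2}$ and quantize with position acting first, so that $\mathrm{Op}_h(a+b)=\psi(-ih\nabla)\chi$. For $E_j\le E$,

$$
\|(1-\psi(-ih\nabla))\chi u_j\|\le\tfrac h3\|\nabla(\chi u_j)\|\le\tfrac13+O(h).
$$

Also $\|\mathrm{Op}_h(b)u_j\|=O(h)$, because $\mathrm{Op}_h(b)=\mathrm{Op}_h(b/q)\,h^{\operatorname{ord}Q}Q+O(h)$ in operator norm [15]. Hence, for large $E$,

$$
\|(1-\chi)u_j\|^2+\|\mathrm{Op}_h(a)u_j\|^2\ge\tfrac18. \tag{7}
$$

We sum over $E_j\le E$. Comparison with the free heat kernel at time $1/E$ gives $\sum|u_j(\mathbf x)|^2\le eE/4\pi$, so the first terms contribute at most $e\varepsilon^2E/4\pi$. The second terms contribute at most the squared Hilbert–Schmidt norm of $\mathrm{Op}_h(a)$, which is below $\varepsilon^2E/4\pi^2$. Since $\varepsilon$ is arbitrary, (A) follows.

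The commutator $[\Delta,P]$ annihilates every labeled state, so by (A) it is zero. The principal symbol $K(\mathbf x,v)$ of $P$ is then conserved by free motion. Such a symbol is a homogeneous polynomial in $v_1$, $v_2$ and $\ell=xv_2-yv_1$ [16]. By induction on the order $m$ of $P$, the operator is a polynomial in $\partial_x$, $\partial_y$ and $L_z$. It is thus defined on the whole plane, and $Pu=cu$ persists under analytic continuation. In operator identities below, $H$ denotes the differential expression $-\Delta$.

Subtracting a polynomial in $H$ from $P$ does not change which states are labeled. We may therefore assume that $K$ is not constant on the set $|v|=1$. Then $\Pi(H,P)\neq0$ for every nonzero polynomial $\Pi$, as its principal symbol shows. By (A), *the labeled states whose pairs $(E,c)$ lie on any given algebraic curve form a thin set.*

Call a connected analytic arc $\Gamma$ a *mirror* of $P$ if, for every $E$, the function $Pu$ vanishes on $\Gamma$ whenever $u$ is a local solution of $Hu=Eu$ that vanishes on $\Gamma$.

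**(B)** *If the labeled states in a set that is not thin have analytic continuations vanishing on subarcs of $\Gamma$, then $\Gamma$ is a mirror. At each point of a mirror, $K$ is invariant under reflection of $v$ in the tangent line. If the mirror is straight, $P$ commutes with the reflection in it.*

Let $t$ be arc length and $n$ the signed distance from $\Gamma$. Eliminating $\partial_n^2$ repeatedly gives

$$
P=\sum_j(A_j+B_j\partial_n)H^j, \tag{8}
$$

where $A_j$ and $B_j$ contain only $t$ derivatives and no term has order above $m$. Let $u$ be a solution vanishing on $\Gamma$, and put $\varphi=\partial_nu|_\Gamma$. Then $Pu|_\Gamma=B\varphi$, where $B=\sum_jE^jB_j|_{n=0}$. By the Cauchy–Kovalevskaya theorem every analytic $\varphi$ occurs, so $\Gamma$ is a mirror exactly when $B\equiv0$. In that case Eq. (8) shows that $K$ is even in the normal component of $v$.

In the same way $\partial_n(Pu)|_\Gamma=T\varphi$, where $T$ is an ordinary differential operator depending polynomially on $E$. A continued labeled state has $\varphi\not\equiv0$ and

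$$
B\varphi=0,\qquad T\varphi=c\varphi. \tag{9}
$$

Suppose that $B\not\equiv0$, and let $d$ be its order. Let $\mathcal O$ be the ring of analytic functions on $\Gamma$, and divide $1,T,\dots,T^d$ on the right by $B$, over the fraction field of $\mathcal O[E]$. The $d+1$ remainders have order below $d$, so they are linearly dependent. Clearing denominators gives

$$
\sum_{i=0}^d b_i(t,E)\,T^i=WB \tag{10}
$$

for some operator $W$ over $\mathcal O[E]$, with $b_i\in\mathcal O[E]$ not all zero. By Eq. (9), $\sum b_i(t,E)c^i=0$ on a subarc, and hence for all $t$. A suitable fixed $t$ places all the pairs $(E,c)$ on one algebraic curve. The set of states is then thin, a contradiction.

Finally let the mirror be straight, with reflection $\sigma$. Solutions that vanish on it are odd, so $P-\sigma P\sigma$ annihilates $e^{iat}\sin bn$ for all real $a,b$. Its full symbol $q$ satisfies $q(\mathbf x;a,b)e^{2ibn}=q(\mathbf x;a,-b)$. For $n\ne0$ the exponential is not rational in $b$, so $q=0$. This proves (B).

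So far we know nothing about the regularity of $\partial\Omega$. The next step uses the two equations satisfied by a labeled state to continue it across the boundary.

**(C)** *A dense set of points of $\partial\Omega$ lies on mirrors.*

With $\partial=\partial_z$, $\bar\partial=\partial_{\bar z}$ and $H=-4\partial\bar\partial$, we can write uniquely

$$
P=\sum_{j=1}^{r}a_j\partial^j+a_0+\sum_{j=1}^{r'}a_{-j}\bar\partial^j. \tag{11}
$$

Here the $a_j$ are polynomials in $z,\bar z,H$, with $H$ on the right, and $r,r'\ge0$ are minimal. The coefficients of $\partial^{r+1}$ and $\bar\partial^{r'+1}$ in $[H,P]=0$ give $\bar\partial a_r=0$ and $\partial a_{-r'}=0$. In particular $r+r'>0$, since $P$ is not a polynomial in $H$.

Replace $H$ by $E$. Put $\alpha=a_r$ if $r>0$, and $\alpha=a_0-c$ if $r=0$. Define $\beta$ from $a_{-r'}$ in the same way. Since $a_r$ does not involve $\bar z$ and $a_{-r'}$ does not involve $z$, there is only a finite set $Z$ of points at which $\alpha\beta$ is the zero polynomial in $(E,c)$.

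For a labeled state, consider the vector $w=(\bar\partial^{r'}u,\dots,u,\dots,\partial^ru)$. The first derivatives of its components are multiples of its components, except for $\partial^{r+1}u$ and $\bar\partial^{r'+1}u$. Applying $\partial$ and $\bar\partial$ to $(P-c)u=0$ expresses $\alpha\,\partial^{r+1}u$ and $\beta\,\bar\partial^{r'+1}u$ in terms of $w$. Thus

$$
\alpha\,\partial w=M_1w,\qquad\beta\,\bar\partial w=M_2w, \tag{12}
$$

with polynomial matrices $M_1$ and $M_2$.

Let $z_0\in\partial\Omega\setminus Z$ lie on the boundary of a disk $D\subset\Omega$. Such points are dense in $\partial\Omega$: take nearest boundary points to interior points, and note that a filled domain has no isolated boundary points. Outside a thin set of states we have $\alpha\beta\ne0$ on a small disk $D'$ centered at $z_0$, whose size may depend on the state. Integrating Eq. (12) along segments from one point of the convex set $D\cap D'$ continues $u$ analytically to a function $\tilde u$ on $D'$.

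Let $O$ be the component of $\Omega\cap D'$ that contains $D\cap D'$, so that $\tilde u=u$ on $O$. The set $D'\cap\partial O$ lies in $\partial\Omega$ and has positive capacity. Otherwise its complement in $D'$ would be connected, hence equal to $O$, and $\Omega$ would not be filled. The function $\tilde u$ vanishes at all regular points of this set. Since $D'$ can be shrunk, any two continued states have common zeros accumulating at $z_0$.

Fix one continued state. The zeros of a nonzero real or imaginary part of it lie, near $z_0$, on finitely many analytic arcs through $z_0$. Every other continued state then vanishes near $z_0$ on one of these arcs. At least one arc serves a set of states that is not thin, and by (B) it is a mirror. This proves (C).

We now connect the quantum problem to the classical one. The theorem of Refs. [2–5] that we need is the following.

*Let $\Gamma$ be an analytic arc that is not straight. Suppose that a real homogeneous polynomial $K$ in $v_1,v_2,\ell$, not constant on $|v|=1$, is invariant under reflection at every point of $\Gamma$. Then $\Gamma$ lies on a conic.*

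In this local form it is contained in Theorem 1.26 of Ref. [5], applied to the normal line field and the integral $K^2/|v|^{2m}$.

**(D)** *After a similarity, $P$ is a polynomial in $H$ and $L_z$, or a polynomial in $H$ and the parabolic or elliptic $S$, or else $P$ has constant coefficients and only straight mirrors.*

Suppose first that there is a curved mirror $\Gamma$. The theorem just quoted, applied to $\operatorname{Re}K$ or $\operatorname{Im}K$, makes it a coordinate line in one of our three systems. For a circle, a parabola, or another central conic, let $s$ be respectively $\ell$, $2\ell v_2$ or $\ell^2-v_2^2$. This is the symbol of $L_z$ or $S$, and $\Gamma$ is a mirror of that operator too. On the oriented unit tangents of $\Gamma$, $s$ takes a constant value $s_0\neq0$, and $s_0\ne-1$ in the elliptic case.

We work in the ring $\mathbb C[v_1,v_2,\ell]/(v_1^2+v_2^2-1)$ of polynomial functions of an oriented line. The element $s-s_0$ generates the prime ideal of a curve. In the first two cases this is seen by solving for $\ell$. In the third it holds because $v_2^2+s_0$ has simple zeros on the complex circle, and so is not a square.

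As in Refs. [2,3], a reflection invariant element $K$ of this ring is constant on the tangents of $\Gamma$. Indeed, if $\phi$ is the direction angle of the tangent,

$$
\frac{d}{dt}K(\Gamma(t),\Gamma'(t))=\Gamma'\cdot\nabla_{\mathbf x}K+\phi'\,\partial_\phi K=0. \tag{13}
$$

The first term vanishes by conservation, and the second by evenness. Hence $K=K_0+(s-s_0)K_1$, where $K_0$ is a constant and $K_1$ is reflection invariant and of lower degree in $\ell$. By induction, $K=F(s)$ on $|v|=1$ for some polynomial $F$.

At a generic point, $s$ is a trigonometric polynomial in $\phi$ of exact degree $d$, where $d=1$ for the circle and $d=2$ otherwise. The symbol $K$ has degree at most $m$ and the parity of $m$. Consequently $K=\sum F_j\,s^j|v|^{m-dj}$, with every exponent $m-dj$ even and nonnegative. Subtracting the corresponding polynomial in $H$ and $L_z$, or in $H$ and $S$, lowers the order of $P$ and keeps $\Gamma$ a mirror. Induction on the order gives (D) in this case.

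Suppose next that all mirrors are straight. Write, uniquely, $P=\sum_{j\le d}P_jL_z^j$, where the $P_j$ have constant coefficients and $P_d\ne0$.

If the mirror lines have no common point, the group generated by their reflections contains a nonzero translation. It comes from two parallel lines, or from the square of a glide reflection. This translation commutes with $P$, and it adds to $L_z$ a nonzero constant vector field $X$. For $d\geq1$ it would change the coefficient of $L_z^{d-1}$ by $dP_dX\ne0$. Hence $d=0$.

If all the lines pass through one point, there are infinitely many of them. Otherwise (C) would force $\Omega$ to contain an unbounded wedge. Then $P$ commutes with a dense set of rotations about that point, and hence with all of them. Taking this point as origin, each $P_j$ is a polynomial in $H$. This completes (D).

In the three curvilinear cases we can now list the mirrors, recovering the classical list of Ref. [2]. We have $K=F(s)$ with $F$ not constant. By Eq. (13), $s$ is constant on the tangents of any mirror. A curved mirror is the envelope of these lines, and so is a coordinate conic.

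The reflection in a straight mirror preserves $K$. It therefore preserves the set of foci (the center, in the polar case), since these are exactly the points where $K$ does not depend on the direction. In the parabolic case it also preserves the direction of the axis, since the leading coefficient of $K$ in $\ell$ is a multiple of a positive power of $v_2$. Thus every mirror lifts to lines $\xi=\text{const}$, $\eta=\text{const}$ or, in the parabolic case, $\eta=\pm\xi$.

In the constant coefficient case we put $\Phi(\zeta)=\zeta$. In all cases we fix a component $\tilde\Omega$ of $\Phi^{-1}(\Omega)$. It is mapped onto $\Omega$, apart from the polar center.

**(E)** *After a thin set of labeled states is discarded, the functions $U=u\circ\Phi$ on $\tilde\Omega$ extend analytically to the whole $\zeta$ plane. Their common zeros consist of a locally finite family of lines, which project to mirrors, and a discrete set.*

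For constant coefficients, the extension follows from Eq. (12). Otherwise (D) shows that, outside finitely many energies, $\Pi(S)U=0$ for a nonzero polynomial $\Pi$ depending on the state. In the polar case we obtain $\Pi$ by multiplying the equation in $L_z$ by the same equation in $-L_z$. By Eq. (4),

$$
\Pi(\partial_\xi^2+Ef)\,U=0,\qquad\Pi(-\partial_\eta^2-Eg)\,U=0. \tag{14}
$$

These are ordinary differential equations with entire coefficients and constant leading coefficient. Hence $U$ is locally a finite sum of products of entire functions of $\xi$ and of $\eta$, and this sum is the extension.

The common zeros lie in the nodal set of one real solution. On each arc of that set they either fill the arc or are discrete. An arc that they fill projects to a mirror by (B). It therefore lies on a line, and every $U$ vanishes on the whole line. This proves (E).

We call these lines the *grid*, and the components of their complement the *chambers*. If reflection in a grid line is a symmetry of the Schrödinger equation, every $U$ is odd under it, and it preserves the grid.

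In the constant coefficient case this applies to all grid lines. A bounded chamber is then a convex polygon whose angles are integer submultiples of $\pi$, and the angle sum shows that it is of type (a). In the parabolic case it applies to the lines $\eta=\pm\xi$. When these belong to the grid, they can therefore cross its coordinate rectangles only as diagonals of squares. So in the curvilinear cases a chamber with bounded image has one of the shapes in (b) and (c).

A chamber $R$ that meets $\tilde\Omega$ lies in it. To see this, note that a point of $\partial\tilde\Omega$ over a regular boundary point is a common zero. The set $R\cap\partial\tilde\Omega$ thus has zero capacity, so the rest of $R$ is connected and lies in $\tilde\Omega$. Since $\Omega$ is filled, the exceptional set is empty.

Now let $R\subset\tilde\Omega$ be a chamber, and let $\gamma$ be a deck transformation such that $\gamma R$ meets $\tilde\Omega$. Then $U\circ\gamma=U$ on an open set, and hence everywhere. So $\gamma$ preserves the grid, and $\gamma R$ is a chamber. This proves Eq. (5). It also shows that the images of two chambers in $\tilde\Omega$ are equal or disjoint. These images are therefore cells, and their union is dense in $\Omega$.

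Each retained state restricts to a nonzero Dirichlet eigenfunction of each cell. The restrictions of one state of energy $E$, extended by zero, have disjoint supports and Rayleigh quotient $E$. So there are at most $N(E)$ cells. Restriction to a cell $C_j$ is injective on each eigenspace, and therefore

$$
N_P(E)\le N_{C_j}(E)+o(E). \tag{15}
$$

Weyl's law now gives Eq. (6), and part (ii) is proved.

If $\delta(P)>1/2$, there is only one cell. To conclude that it equals $\Omega$, we must exclude that it is joined to itself across a grid line. Suppose that a grid line $\Lambda$ meets $\tilde\Omega$. At a generic point of the intersection, the two adjacent chambers have the same image. They are thus $R$ and $\gamma R$, with $\gamma\ne\mathrm{id}$ and $U\circ\gamma=U$ for all $U$. There are two possibilities.

If $\gamma$ is a half turn, its center lies on $\Lambda$, since $R$ and $\gamma R$ touch $\Lambda$ from opposite sides. The center is a branch point of $\Phi$, so the reflection $\sigma$ in $\Lambda$ preserves $f+g$. Every $U$ is then odd under $\sigma$, and hence under the reflection $\sigma\gamma$. The latter maps the convex set $R$ to itself, so its axis is a grid line that crosses $R$. This is impossible.

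If $\gamma$ is a translation, Eq. (5) forces $R=I_1\times(b,b+2\pi)$, and every $U$ has period $2\pi$ in $\eta$. On such functions $-\partial_\eta^2-Eg$ is symmetric. By Eq. (14), $U$ is then a finite sum of eigenfunctions of $S$, each of which is a polynomial in $S$ applied to $U$. By Eq. (4) these vanish on $\eta=b$. At fixed $\xi$, each is a $2\pi$ periodic solution of

$$
Y''+(Eg+\kappa)Y=0,\qquad Y(b)=0. \tag{16}
$$

Since $g$ has period $\pi$, the functions $Y(\eta)\pm Y(\eta+\pi)$ solve the same differential equation. One of them is zero. Otherwise their Wronskian would be a nonzero constant that changes sign under $\eta\to\eta+\pi$. Thus $Y(b+\pi)=0$, and $\eta=b+\pi$ is a grid line crossing $R$. This is again impossible, so $\Omega$ is a cell.

By (B), $P$ commutes with the reflections in the straight sides of this cell. It is therefore even in $L_z$ if the cell is polar with a radial side, and even in $S$ for type (c). The construction in part (i) then gives a complete set of states labeled by $P$. In a disk or annulus one chooses the angular factors $e^{ij\eta}$.

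For sharpness, take any sector or pacman of angle $\theta$, and let $k\geq2$. Cut $k-1$ short radial slits inward from its arc, at the angles $j\theta/k$. The states $J_{\lambda_p}(\sqrt E\,\rho)\sin\lambda_p\eta$ with $p$ divisible by $k$, where $\rho=e^\xi$, vanish on the slits and remain eigenfunctions. Their fraction is $1/k$. The slits lie on grid lines, so Eq. (6) gives $\delta(L_z^2)=1/k$ exactly. This billiard is not a cell, since a slit in a polar cell can have its tip only at the center. The case $k=2$ completes the proof of the theorem.

We can now say what distinguishes the billiards of Ref. [1]. The map $\Phi$ preserves angles, except at its branch points, where it doubles them. Apart from the apex of a polar cell, the corners of cells therefore have the angles

$$
\frac\pi6,\quad\frac\pi4,\quad\frac\pi3,\quad\frac\pi2,\quad2\pi. \tag{17}
$$

*A billiard with $\delta(P)>1/2$ and a corner of any other angle is a sector or a pacman, with its apex at that corner.* In particular, suppose that two billiards with labeled fractions above $1/2$ have complementary corners $\theta$ and $2\pi-\theta$, with $0<\theta<\pi$, so that their corner indices obey Eq. (1). Then the second is a pacman. The first is a sector unless $\theta$ appears in Eq. (17).

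The operator is rigid as well. In a sector or pacman with $\delta(P)>0$, the arc and the radii are mirrors. By (B) and the proof of (D), *$P$ is a polynomial in $H$ and $L_z^2$.*

Part (ii) also separates quantum from classical integrability. If $\delta(P)>0$, a corner whose angle is not a multiple of $\pi/12$ must be the center of the polar system. The regular pentagon has five such corners, so $\delta(P)=0$ for every $P$, although its classical motion has a polynomial integral. In the mushroom billiard with a semicircular cap and a rectangular stem [17], $\ell^2$ is conserved on a set of orbits of positive measure. The sides of the stem are not radial, so here too no differential operator labels a positive fraction of the states.

In conclusion, we have classified the planar Dirichlet billiards that have a good quantum number given by a differential operator, with no restriction on its order or on the boundary. No labeled fraction lies strictly between $1/2$ and $1$. Among the fully labeled billiards, a continuously variable fractional index occurs only at the apex of the sector and the pacman. For fractions at most $1/2$ we have given the necessary condition (ii) and examples with every value $1/k$, but we have not determined exactly which unions of cells occur. Approximate quantum numbers, nonlocal ones such as parity, and billiards in a magnetic field lie outside the present analysis.

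---

[1] A. Góngora-T, J. V. José, S. Schaffner and P. H. E. Tiesinga, *Quantum and classical solutions for a free particle in wedge billiards*, Phys. Lett. A **274**, 117 (2000).

[2] S. V. Bolotin, *Integrable billiards on surfaces of constant curvature*, Math. Notes **51**, 117 (1992).

[3] M. Bialy and A. E. Mironov, *Angular billiard and algebraic Birkhoff conjecture*, Adv. Math. **313**, 102 (2017).

[4] A. Glutsyuk, *On polynomially integrable Birkhoff billiards on surfaces of constant curvature*, J. Eur. Math. Soc. **23**, 995 (2021).

[5] A. Glutsyuk, *On rationally integrable planar dual and projective billiards*, arXiv:2112.07056.

[6] P. J. Richens and M. V. Berry, Physica D **2**, 495 (1981).

[7] R. van Zon and Th. W. Ruijgrok, Eur. J. Phys. **19**, 77 (1998).

[8] W. Miller, Jr., *Symmetry and Separation of Variables* (Addison-Wesley, 1977).

[9] B. J. McCartin, Appl. Math. Sci. **2**, 2891 (2008).

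[10] J. Rowlett, M. Blom, H. Nordell, O. Thim and J. Vahnberg, Amer. Math. Monthly **128**, 387 (2021).

[11] F. Whitton, *Corner regularity of Laplacian eigenfunctions*, arXiv:2610.09095.

[12] R. L. Frank, A. Laptev and T. Weidl, *Schrödinger Operators: Eigenvalues and Lieb–Thirring Inequalities* (Cambridge University Press, 2022).

[13] T. Ransford, *Potential Theory in the Complex Plane* (Cambridge University Press, 1995). For nodal sets, see S.-Y. Cheng, Comment. Math. Helv. **51**, 43 (1976).

[14] A. Ramani, A. Kalliterakis, B. Grammaticos and B. Dorizzi, Phys. Lett. A **115**, 25 (1986).

[15] M. Zworski, *Semiclassical Analysis* (American Mathematical Society, 2012), Chap. 4.

[16] G. Thompson, *Killing tensors in spaces of constant curvature*, J. Math. Phys. **27**, 2693 (1986).

[17] L. A. Bunimovich, Chaos **11**, 802 (2001).
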